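\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\numberwithin{equation}{section}
\newcommand{\nc}{\newcommand}
\nc{\BA}{\mathbb A}\nc{\BF}{\mathbb F}\nc{\BG}{\mathbb G}\nc{\BP}{\mathbb P}
\nc{\Ql}{\overline{\mathbb Q}_\ell}\nc{\kk}{\Bbbk}\nc{\ep}{\varepsilon}
\nc{\CA}{\mathcal A}\nc{\CC}{\mathcal C}\nc{\CE}{\mathcal E}\nc{\CF}{\mathcal F}
\nc{\CG}{\mathcal G}\nc{\CH}{\mathcal H}\nc{\CJ}{\mathcal J}\nc{\CK}{\mathcal K}
\nc{\CL}{\mathcal L}\nc{\CN}{\mathcal N}\nc{\CP}{\mathcal P}\nc{\CS}{\mathcal S}
\nc{\CZ}{\mathcal Z}\nc{\sM}{\mathsf M}\nc{\sP}{\mathsf P}\nc{\one}{\mathbf 1}
\nc{\pD}{{}^p\!D}\nc{\ord}{\operatorname{ord}}\nc{\Res}{\operatorname{Res}}
\nc{\Cone}{\operatorname{Cone}}\nc{\Sym}{\operatorname{Sym}}

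\begin{document}
\title[Moments of twisted $L$-functions]
{Moments of twisted $L$-functions to an arbitrary modulus over $\BF_q(t)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\CF$ be an irreducible Galois representation of $\BF_q(t)$ of rank $r\geq2$ with connected projective monodromy, for instance the Tate module of a non-isotrivial elliptic curve. Consider its twists by the primitive Dirichlet characters to a single modulus $Q$ prime to the conductor. We prove the conjecture of Conrey, Farmer, Keating, Rubinstein and Snaith for the $2k$-th moment of this family, with a power saving, for every $k$ and every fixed $q$ large enough in terms of $k$, $r$ and the residual monodromy. The modulus is otherwise arbitrary. In particular it may be prime, and we do not average over it.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Twisted $L$-functions}
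Let $U\subset\BP^1$ be a dense open subset over $\BF_q$. Let $\CF$ be a lisse $\Ql$-sheaf on $U$ of rank $r\geq2$, pure of weight $0$ for a fixed isomorphism $\Ql\simeq\mathbb C$. We assume throughout that $\CF$ is irreducible and that the Zariski closure $G$ of the image of $\pi_1(U)$ in $PGL_r$ is connected. Then $G$ is semisimple, so the geometric fundamental group is also dense in it. Choose a stable lattice in $\CF$, and let $\mu(\CF)$ be the order of the geometric monodromy group of its reduction.

Let $Q\in\BF_q[t]$ be monic of degree $n$, with roots in $U$. For a character $\nu$ of $\BF_q^\times$, let $X(Q,\nu)$ be the set of primitive Dirichlet characters modulo $Q$ which restrict to $\nu$. These $q-1$ sets partition the primitive characters. We write $L(x,\CF\otimes\chi)$ for the complete $L$-function in the variable $x=q^{1/2-s}$. It is a polynomial whose degree $N=rn+O_\CF(1)$ is constant on $X(Q,\nu)$, and
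\begin{equation}\label{fe}
L(x,\CF\otimes\chi)=\epsilon(\CF\otimes\chi)\,x^NL(x^{-1},\CF^\vee\otimes\bar\chi),
\qquad \epsilon(\CF\otimes\chi)\,\epsilon(\CF^\vee\otimes\bar\chi)=1 .
\end{equation}
Fix $k\geq1$. Put $(\CF_i,\ep_i)=(\CF,1)$ for $1\leq i\leq k$, and $(\CF_i,\ep_i)=(\CF^\vee,-1)$ for $k<i\leq2k$. The shifted moment is
$$\sM(x)=\frac1{\#X(Q,\nu)}\sum_{\chi\in X(Q,\nu)}\ \prod_{i=1}^{2k}L(x_i,\CF_i\otimes\chi^{\ep_i}).$$

\subsection{The predicted main term}\label{pred}
Let $\lambda_i(a)$ be the Dirichlet coefficients of $\CF_i$. The Euler factor $L_{\infty,i}$ of $\CF_i\otimes\chi^{\ep_i}$ at $\infty$ depends on $\chi$ only through $\nu$. Summing over monic polynomials prime to $Q$, set
$$Z(x)=\prod_iL_{\infty,i}(x_i)\sum_{a_1\cdots a_k=a_{k+1}\cdots a_{2k}}\ \prod_i\lambda_i(a_i)\Big(\frac{x_i}{\sqrt q}\Big)^{\deg a_i}
=\frac{\CA(x)}{\prod_{i\leq k<i'}(1-x_ix_{i'})}.$$
For $|x_i|\leq q^{1/8}$, the Euler factor at a good prime $P\nmid Q$ agrees up to $1+O(|P|^{-3/2})$ with that of a product of $k^2$ $L$-functions of $\CF\otimes\CF^\vee$. By the Riemann hypothesis \cite{D}, $\CA$ is therefore holomorphic in this polydisc, and is $O_\CF(C^n)$ there with $C=C(k,r)$.

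The symmetric group $S_{2k}$ acts on $x$ by permuting the $x_i^{\ep_i}$. Call $S\subset\{1,\dots,2k\}$ \emph{balanced} if $\sum_{i\in S}\ep_i=0$. Let $x^S$ be the image of $x$ under an involution which exchanges the two halves of $S$ and fixes the other indices. The recipe of \cite{CFKRS} predicts the main term
$$\sP(x)=\sum_{S\text{ balanced}}Z(x^S)\prod_{i\in S}x_i^N .$$
Put $\Pi(x)=\prod_{i<i'}(x_i^{\ep_i}-x_{i'}^{\ep_{i'}})$. Up to a monomial factor, $\Pi\sP$ is antisymmetric and holomorphic for $q^{-1/8}\leq|x_i|\leq q^{1/8}$. So $\sP$ has no poles there. Our main result confirms the prediction.

\begin{Thm}\label{main}
For all $k,r,\mu$ there are $\delta>0$ and $q_0$ with the following property. If $q\geq q_0$ and $\mu(\CF)\leq\mu$, then
$$\sM(x)=\sP(x)+O(q^{-\delta n})$$
for all $Q$ and $\nu$ as above and all $x$ with $q^{-\delta}\leq|x_i|\leq q^\delta$. The implied constant depends only on $k,q,\CF$.
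\end{Thm}

\begin{Cor}\label{ell}
For every $k$ there is $q_0(k)$ with the following property. Let $q\geq q_0(k)$ and let $E/\BF_q(t)$ be a non-isotrivial elliptic curve. As $\deg Q\to\infty$ through moduli prime to the conductor of $E$,
$$\frac1{\#X(Q,\nu)}\sum_{\chi\in X(Q,\nu)}|L(E,\chi,1)|^{2k}\sim
\CA(1,\dots,1)\prod_{i=0}^{k-1}\frac{i!}{(i+k)!}\cdot(2\deg Q)^{k^2}.$$
\end{Cor}

\subsection{Relation with earlier works}
The shape of the leading term was predicted by Keating and Snaith \cite{KeS}. Over $\mathbb Q$, the second moment for $r=2$ and a prime modulus was evaluated in \cite{BFKMM,KMS}, and lower bounds for higher moments are given in \cite{GHW}.

Over $\BF_q(t)$ our family has been studied in the limit $q\to\infty$, where only the random matrix factor is visible. This was done by Hall, Keating and Roditty-Gershon \cite{HKR} for squarefree moduli, and by Sawin \cite{S2} for powers of a linear prime. For fixed $q$, Sawin \cite{S1} reduced the conjecture for $r=1$ and $Q=t^n$ to a hypothesis on vanishing of cohomology, and discussed twisted families and squarefree moduli as possible extensions. The moment conjecture for quadratic characters and large fixed $q$ was proved in \cite{BDPW,MPPR}. There the modulus is averaged, and the proof uses homological stability for the space of moduli. For $r\geq2$, fixed $q$ and one prime modulus, we know of no earlier asymptotic formula with $k\geq2$.

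We follow \cite{S1,S3} in combining a linear range of vanishing with exponential bounds for Betti numbers. Multiplication by $\Pi$ is also taken from \cite{S1}.

\subsection{Outline of the proof}
Orthogonality turns the coefficients of $\sM$ into exponential sums over pairs $(\rho,\omega)$. Here $\rho$ is a multiple of $\prod a_i^{\ep_i}$, $\omega$ is a polynomial of degree $<n$, and the phase is the sum of the residues of $(\rho-1)\,\omega\,dt/Q$ at the roots of $Q$. We apply stationary phase as $\omega\to\infty$. The critical locus is small away from the diagonal $\rho=1$, while the diagonal carries all the terms of $\sP$.

We do not compute the diagonal contribution directly. Instead we modify the Euler factors at a bounded number of points, called \emph{screens}, so that it vanishes (Theorem~\ref{van}). A screen multiplies the product of $L$-functions by a Laurent polynomial in one value of $\chi$. There are enough of these polynomials to recover $\sM$ by linear algebra.

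\subsection{Remark}
There is no restriction on the characteristic or on the ramification of $\CF$. We do not reach small $q$, nor the square-root error term predicted in \cite{CFKRS}. From now on $C$ and $O(\cdot)$ denote constants depending only on $k,r,\mu$ unless indicated otherwise, and $n$ is large in terms of $\CF$.

\section{Recollections about nearby cycles}

\subsection{Notations}
In Sections 2--5 we work over $\kk=\overline\BF_q$. Functors are derived, and $\CL_\psi$ is the Artin--Schreier sheaf. For a complex on $X\times\BG_m$, let $\Psi$ denote nearby cycles at $\hbar=0$, where $\hbar$ is the coordinate on $\BG_m$. This functor commutes with smooth pullback, proper direct image and external products. It is exact for the perverse $t$-structures of the generic and special fibres \cite{BBD,I}.

For a complex $F$ on a smooth curve $X$, let $F^{(d)}$ be the $S_d$-invariant part of the direct image of $F^{\boxtimes d}$ on $\Sym^dX$. Its traces are the Dirichlet coefficients of the $L$-function of $F$.

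\begin{Lem}\label{nonst}
Let $\CH$ be a complex on $X\times\BG_m$.

a) Let $s$ be a function on $X$ along whose zeros $\CH$ vanishes, for example $s=1$. Let $f$ be a function on an open subset of $X\times\BA^1_\eta$. Then $\Psi(\CH\otimes\CL_\psi(f/s\hbar))=0$ wherever $\partial f/\partial\eta\ne0$.

b) Let $K$ be a $\BG_m$-equivariant complex on $\BA^d_\alpha$, with Fourier transform $\widehat K$ on $\BA^d_\xi$. Let $f$ be a function on an open subset of $\BA^d_\xi\times X$. Then
$$\Psi\big(K\otimes\CH\otimes\CL_\psi((\langle\alpha,\xi\rangle+f)/\hbar)\big)[d]$$
is supported on the graph $\alpha=-\partial_\xi f$, and equals $\Psi(\widehat K\otimes\CH\otimes\CL_\psi(f/\hbar))$ there.
\end{Lem}

\begin{proof}
a) Use $f$ as an \'etale coordinate in place of $\eta$. The extension by zero of $\CL_\psi(\eta/y)$ is universally locally acyclic over the $y$-line \cite[2.4.4]{KL}. Apply this with $y=s\hbar$.

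b) The statement about the support follows from a), with $\eta$ a coordinate of $\xi$. Compactify $\BA^d_\alpha$ to $\BP^d$ and extend by zero. Near infinity write $\alpha=\alpha'/s$. The phase is $(\langle\alpha',\xi\rangle+sf)/s\hbar$, so $\Psi$ vanishes there by a). Hence $\Psi$ commutes with integration over $\alpha$. Finally, $\widehat K(\xi/\hbar)\simeq\widehat K(\xi)$.
\end{proof}

\subsection{The limit at infinity}\label{inf}
For a complex $\CG$ on a vector bundle $\pi:E\to X$, put $\CG^\infty=\Psi(\CG(e/\hbar))$. This is Fourier dual to specialization along the zero section, and so is a form of microlocalization, cf.\ \cite{SXY}. We need three facts from \cite[\S\S6,8]{V}:
\begin{enumerate}
\item the specialization of a complex along a closed subscheme is monodromic;
\item its restriction to the zero section is the restriction of the original complex;
\item $\pi_!\simeq0^!$ on monodromic complexes.
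\end{enumerate}
Extend $\CG$ by zero to $\BP(E\oplus1)$. Away from the zero section of $E$, our nearby cycles are the specialization along the divisor at infinity. By (2) they vanish on that divisor. Consequently
\begin{equation}\label{push}
\CG^\infty\text{ is monodromic,}\qquad \pi_!\CG^\infty\simeq\pi_!\CG .
\end{equation}

\begin{Lem}\label{lef}
Let $\CH\in D^{\leq b}$ be a monodromic complex on a vector space $V$, and $\iota:L\hookrightarrow V$ a subspace. Suppose that the support of $\iota^!\CH$ has codimension $\geq J$ in $L$. Then $H^i_c(V,\CH)=0$ for $i>b+2\dim V-J$.
\end{Lem}

\begin{proof}
We have $R\Gamma_c(V,\CH)=0^!\iota^!\CH$. By Artin's theorem, $\iota^!\CH\in\pD^{\leq b+\dim V+\operatorname{codim}L}$. The costalks of a perverse sheaf lie in degrees at most the dimension of its support.
\end{proof}

\begin{Lem}\label{conv}
Let $\iota:X\to\BG$ be a map from a smooth connected curve to a commutative algebraic group. Let $F[1]$ be a perverse sheaf on $X$ whose generic local system has no constituent of rank one. Then $!$-convolution with the $!$-direct image of $F^{(d)}[d]$ on $\BG$ preserves $\pD^{\leq0}(\BG)$.
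\end{Lem}

\begin{proof}
This operation is a direct summand of the $d$-th power of the operation for $d=1$. Punctual sheaves act by translations. So we may take $d=1$, $F$ lisse and irreducible, and apply the operation to a simple perverse sheaf $P$. The action map $m:\BG\times X\to\BG$ is smooth with connected fibres of dimension one. Thus $m_!(P\boxtimes F[1])\in\pD^{\leq1}$. If its ${}^pH^1$ has a simple quotient $P'$, adjunction gives a nonzero map $P\boxtimes F[1]\to m^*P'[1]$. Both sides are simple, so this is an isomorphism. Restricting to a point of $X$, we find that $P^{\oplus\operatorname{rk}F}$ is simple, a contradiction.
\end{proof}

\section{Local structure of the phase}

\subsection{Models}
Let $\Omega$ be the space of polynomials of degree $<n$, identified with $\kk[t]/Q$. Let $\tau(f)$ be the sum of the residues of $f\,dt/Q$ at the roots of $Q$. We write $\Res_B$ for the sum of the residues at the roots of $B$. Let $\jmath:\BG_m\hookrightarrow\BA^1$. The \emph{labels} $\one,\delta,!,*$ stand for the complexes $\Ql,\ \delta_0[-1],\ \jmath_!\Ql,\ \jmath_*\Ql$ on $\BA^1$. The Fourier transform exchanges $\one$ with $\delta$, and $!$ with $*$.

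Sometimes one root $v_0$ of $Q$ will be \emph{marked}. We then put $\CJ=(\jmath_*\Ql)(\omega(v_0))$ on $\Omega$, and $Q_-=Q/(t-v_0)$. Otherwise $\CJ=\Ql$ and $Q_-=Q$.

A \emph{model} consists of a smooth variety $Y$, a perverse sheaf $\CK$ on it, and a ratio $\rho=A/B$. Here $A,B$ are polynomials in $t$ with coefficients regular on $Y$, given locally up to a common unit. We require that $\CK$ vanish wherever $AB$ is not prime to $Q$. On $Y\times\Omega$ we have the perverse sheaves
$$\CG=\CK\otimes\CL_\psi\big(\tau(\omega(\rho-1))\big)\otimes\CJ[n],\qquad M=M(Y)=\CG^\infty .$$
They depend exactly on $\CK$. In a product of models, the functions $\rho$ are multiplied. By $M$ \emph{along a family} we mean its pullback under a map to $Y\times\Omega$.

A \emph{factor} of sign $\ep$ and degree $d$ is the following model. The variety is that of monic polynomials $a$ of degree $d$, and $\rho=a^\ep$. Where $a$ is prime to $Q$, the sheaf is $\bigotimes_vK_v(a(v))[d]$, for labels $K_v$ at finitely many points $v$ with $Q(v)\ne0$.

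\begin{Lem}[Deformation]\label{def}
a) Let $y\mapsto y_\eta$ be a one-parameter deformation of the identity of $Y$, defined near a point $y$. Suppose that it preserves $\CK$ up to a lisse factor of rank one, and multiplies $\rho\bmod Q$ by a regular unit $u_\eta=1+\eta g+\cdots$. If $\tau(\omega g)\ne0$, then $M$ vanishes near $(y,\omega)$.

b) Suppose that $Y$ is the product of a factor $a$ and another model. Let $H=\prod(t-v)$, over the points where $a$ is labelled. Then $a\mid H\omega$ on the support of $M$.

c) On the support of $M$ we have $A\equiv B\pmod{Q_-}$.
\end{Lem}

\begin{proof}
a) Deform $\omega$ to $\omega/u_\eta\bmod Q$ at the same time. This preserves $\tau(\omega\rho)$ and $\CJ$. The rest of the phase is regular, with derivative $\tau(\omega g)$. The deformation is a smooth map near $\eta=0$, so Lemma~\ref{nonst}a applies to the pullback of $M$.

b) For a polynomial $f$, write $QHf=a'-ag$ with $\deg a'<\deg a$. Apply a) to the deformation $a+\eta a'\equiv a(1+\eta g)\pmod{QH}$. The residue theorem gives $\tau(\omega g)=-\Res_a(H\omega f\,dt/a)$, first for $a$ prime to $Q$ and then for all $a$. This vanishes for all $f$ only if $a\mid H\omega$.

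c) Deform $\omega$ to $\omega+\eta Bf$, with $f$ divisible by $Q/Q_-$. The phase changes by $\eta\,\tau(f(A-B))$, and we apply Lemma~\ref{nonst}a.
\end{proof}

\begin{Lem}[Cancellation]\label{canc}
Let $Y$ be the product of a model $Y'$ and two unlabelled factors $c,\tilde c$ of the same degree and of signs $+,-$. Consider a family on which $c=\tilde c$ divides $\omega$ and is prime to $Q\omega/c$. Along it, $M(Y)\simeq M(Y')$.
\end{Lem}

\begin{proof}
Put $\omega'=\omega c/\tilde c\bmod Q$ and $\alpha=c-\tilde c$. The phase becomes
$$\tau(\omega'(\rho'-1))+\tau(\omega'\alpha/c)=\tau(\omega'(\rho'-1))+\langle\alpha,\xi\rangle,\qquad
\langle\alpha,\xi\rangle=-\Res_c\frac{\alpha\omega'dt}{Qc}.$$
The covector $\xi$ is obtained from $\omega'\bmod c$ by an invertible matrix. On the family it vanishes, and the derivative of $\omega'\bmod c$ with respect to $c$ is multiplication by the unit $-\omega/c$. So $(\alpha,\xi,y',\omega')$ is an \'etale map near the family. Apply Lemma~\ref{nonst}b with $K$ constant and $f=0$.
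\end{proof}

\begin{Lem}[Duality]\label{dual}
Assume that no root is marked. Let $Y$ be the product of $Y'$ and two factors $a_1,a_2$ of signs $+,-$, labelled only at $v$, with degrees in $[1,n-1]$. Let $Y^\vee$ be obtained by replacing each $a_i$ by a factor $a_i^\vee$ of degree $n-\deg a_i$, with the opposite sign and the Fourier transformed label. Consider a family on which $\rho=1$, $\omega AB$ is prime to $Q$, and
$$(t-v)\,\omega=\zeta a_1a_1^\vee=\zeta a_2a_2^\vee,\qquad\zeta\in\BG_m .$$
Along it, $M(Y)\simeq M(Y^\vee)$.
\end{Lem}

\begin{proof}
Take $v=0$ and $d=\deg a_1$. Use $w=\omega\rho'/a_2\bmod Q$ in place of $\omega$. The phase is $\tau(a_1w)-\tau(wa_2/\rho')$. It is linear in the coefficients of $a_1$, which are paired with the independent coordinates $\xi_l=\tau(t^lw)$, $0\leq l<d$.

Lemma~\ref{nonst}b eliminates $a_1$. It imposes $\xi_1=\dots=\xi_{d-1}=0$ and puts the transformed label on $\xi_0$. These equations say that $tw\bmod Q$ has degree $\leq n-d$. Near the family we may write it as $\zeta a_1^\vee$. Then $\xi_0=-\zeta a_1^\vee(0)/Q(0)$ and $\tau(t^dw)=\zeta$. We are left with the variables $(\zeta,a_1^\vee,a_2,y')$, the labels of $a_1^\vee$ and $a_2$, and the phase
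$$\zeta\big(1-\tau(a_1^\vee a_2/t\rho')\big).$$
Eliminating $a_2^\vee$ from $Y^\vee$ gives exactly the same data, with the same shift. In both cases the family lies on the graph of Lemma~\ref{nonst}b, because the derivative of the phase in $\omega$ vanishes when $\rho=1$.
\end{proof}

\subsection{Factorization}\label{fact}
Our phase is a pairing of $\omega$ with the principal parts of a rational function, like the superpotential on zastava spaces. We split it over disjoint groups of poles as in \cite[\S\S3,6]{BDF}.

Let $Y=Y_0\times\prod_vY_v$, for finitely many $v\in\BA^1$, and work near a point of $Y$. Suppose that $A_v,B_v$ are monic of the same degree, and are powers of $t-v$ at this point. Suppose that $A_0,B_0$ have degree $\leq s$ and vanish at no $v$. Regard $B_0$ as a form of degree $s$ and $\omega$ as a form of degree $n-1$. Put
$$D_v=\operatorname{div}((t-v)B_v),\qquad D_0=\operatorname{div}B_0+(s+1)\infty .$$
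If the marked root is one of the $v$, attach $\CJ$ to that $v$. Otherwise add the marked root to $D_0$ and attach $\CJ$ to the index $0$. Put $\omega_v=(\omega\rho/\rho_v)|_{D_v}$ and $\omega_0=(\omega\rho/\rho_0)|_{D_0}$. Since $\rho_v(\infty)=1$, the residue theorem gives, wherever $\CK\ne0$,
$$\tau(\omega(\rho-1))=-(\Res_{B_0}+\Res_\infty)\frac{\omega_0(\rho_0-1)dt}Q-\sum_v\Res_{B_v}\frac{\omega_v\rho_v\,dt}Q .$$
Define perverse sheaves $\CG_0,\CG_v$ on the bundles of $\omega_0,\omega_v$ over $Y_0,Y_v$ by using these summands as phases. Put $\CN_0=\CG_0^\infty$ and $\CN_v=\CG_v^\infty$. If the divisors have total degree $\leq n$, then $\omega\mapsto(\omega_0,(\omega_v))$ is a linear surjection. In that case
\begin{equation}\label{kun}
M(Y)\simeq\CN_0(\omega_0)\otimes\bigotimes_v\CN_v(\omega_v)\,\Big[n-\deg D_0-\sum_v\deg D_v\Big].
\end{equation}
In the same way $M(Y_v)\simeq\CN_v(\omega|_{D_v})[n-\deg D_v]$, where a root is marked only if it equals $v$.

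\section{Screens}

\subsection{Definitions}\label{scr}
A \emph{type} is a vector $e\in\{0,\dots,r\}^{2k}$ with $\sum\ep_ie_i=0$. Put $|e|=\sum e_i$ and $W_e=\bigotimes_i\Lambda^{e_i}\CF_i$. This is a representation of $G$. Let $\overline W_e$ be its space of coinvariants. Since $G$ is connected and semisimple, the kernel of $W_e\to\overline W_e$ has no constituent of rank one.

A \emph{screen} of type $e$ consists of a point $v\in U\cap\BA^1$ with $Q(v)\ne0$, subspaces $V_i\subset\CF_{i,v}$ of dimensions $e_i$, a sign $\sigma$, and an integer $1\leq l\leq kr$. Its \emph{line} is $\bigotimes_i\det V_i\subset W_{e,v}$, and its \emph{twist} is $(t-v)^{\sigma(l-|e|/2)}$. We attach to it maps of labels $K_i^-\to K_i^+$ at $v$, namely
$$\one\to*\quad\text{if }\ep_i=\sigma,\qquad\qquad !\to\one\quad\text{if }\ep_i=-\sigma .$$
A marked root is counted as a screen of type $0$, with $K_i^\pm=\one$ and no twist. A system of screens at distinct points is \emph{complete} if, for every $e$, the lines of the screens of type $e$ project to a basis of $\overline W_e$.

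Fix such a system and a finite set of further points of $U$, called \emph{punctures}. Let $\Sigma$ consist of the screens, the punctures, the roots of $Q$, the point $\infty$ and $\BP^1\setminus U$. Let $F_i$ be the middle extension of $\CF_i$ to $\BA^1$, modified in two ways. It is extended by zero across the punctures and the roots of $Q$. Near a screen it is
\begin{equation}\label{Fi}
F_i=\Cone\big(\CF_i\otimes K_i^+\to(\CF_{i,v}/V_i)\otimes\Cone(K_i^-\to K_i^+)\big)[-1].
\end{equation}
On the strict henselization at $v$ this is $(K_i^+)^{\oplus e_i}\oplus(K_i^-)^{\oplus(r-e_i)}$. Thus $F_i[1]$ is perverse.

Let $h$ be the product of the twists, and let $d\in\mathbb N^{2k}$. On the space $Y^\circ$ of $\kappa\in\BG_m$ and monic polynomials $a_i$ of degrees $d_i$, put
$$\rho=\kappa h\prod a_i^{\ep_i},\qquad\CK=\CL_\nu^{-1}(\kappa)\boxtimes F_1^{(d_1)}\boxtimes\dots\boxtimes F_{2k}^{(d_{2k})}\,[|d|+1],$$
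where $\CL_\nu$ is the Kummer sheaf. We compactify $Y^\circ$ to a $\BP^1$-bundle $Y$ over $\prod\BP^{d_i}$: the $a_i$ become nonzero forms of degrees $d_i$, and the scalar factor of $\rho$ may be $0$ or $\infty$. Extending $\CK$ by zero, we obtain a model.

\begin{Thm}\label{van}
There is $\gamma=\gamma(k,r,\mu)>0$ with the following property. Let $j\leq\gamma n$ be large in terms of $\CF$. Suppose that at most $j$ points of $\Sigma$ are not roots of $Q$, and that the system of screens is complete. Then for every $d$,
$$H^i_c(Y\times\Omega,\CG)=0\quad\text{for }i>n+1-j .$$
\end{Thm}

The proof occupies this section and the next. For $\omega\ne0$ and $p\in\BP^1$, let $o(p)$ be the order at $p$ of $\omega$, regarded as a form of degree $n-1$.

\subsection{Reduction modulo $\ell$}\label{modl}
Let $\varphi:X'\to\BP^1$ be the cover given by an $\ell$-Sylow subgroup of the residual geometric monodromy group. Its degree is at most $\mu$ and prime to $\ell$, and the reduction of $\varphi^*\CF_i$ is unipotent. For a lattice, the stalks of $\CF_i^{(d)}$ are products of divided powers, so its formation commutes with reduction. Hence over any open $U'\subset U$ the reduction of $\CF_i^{(d)}$ is a direct summand of a filtered sheaf of the following kind. Its graded pieces are the direct images of the constant sheaves on $\prod_{l=1}^r\Sym^{m_l}\varphi^{-1}(U')$, with $\sum m_l=d$.

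\begin{Lem}\label{supp}
At a point of the support of $M$ with $\omega\ne0$ we have $\ord_pa_i\leq C\,o(p)+C_p$ for all $p\in\BP^1$. Here $C_p=0$ outside $\Sigma$, and $\sum C_p=O(j)$. For $p\notin\Sigma$ we have $\ord_pa_i\leq r\,o(p)$.
\end{Lem}

\begin{proof}
\'Etale locally, $Y$ is a product of models, one for the roots near each $p$. Let $p\in U\cap\BA^1$. On the strict henselization at $p$, the complex $F_i$ is a sum of $r$ labels. So $F_i^{(m)}$ is a sum of finite direct images from products of $r$ factors. Lemma~\ref{def}b gives $\ord_pa_i\leq r(o(p)+1)$ at the punctures and the screens, and $\ord_pa_i\leq r\,o(p)$ at the other such points.

Now let $p=\infty$ or $p\notin U$. Lemma~\ref{def}a, applied to the scaling of $\rho$, gives $\tau(\omega)=0$. So $\theta=\omega\,dt/Q$ is regular away from the roots of $Q$. The middle extension at $p$ is a perverse quotient of the extension by zero, and the same holds for their symmetric powers. By exactness it is enough to treat the extension by zero. Vanishing of $M$ can be checked modulo $\ell$, where Lemma~\ref{def} remains valid.

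By \ref{modl} we are reduced to divisors on $X'$ near $mp'$, where $\varphi(p')=p$. These are monic polynomials $a$ of degree $m$ in a local coordinate $\varpi$ at $p'$. The sheaf is extended by zero from $a(0)\ne0$, where it is constant, or a Kummer sheaf in $a(0)$ up to a lisse factor. For $1\leq l<m$ the deformation $a+\eta\varpi^l$ preserves it, and
$$\tau(\omega g)=-\Res_p(g\theta)=\pm\Res_{p'}(\varpi^{l-m}\varphi^*\theta).$$
Hence $m\leq1+\ord_{p'}\varphi^*\theta\leq\mu\,o(p)+O_\CF(1)$.
\end{proof}

\begin{Lem}\label{off}
The part of the support of $M$ on which $\omega\ne0$ and $\rho\ne1$ has dimension $\leq n+1-j$.
\end{Lem}

\begin{proof}
By Lemma~\ref{supp}, its fibres over $\Omega$ have dimension $\leq1$. Suppose that there is a larger component. At its generic point $\omega$ has $n-j$ algebraically independent roots. So it has $n-2j$ algebraically independent simple roots $p_l$. By Lemmas \ref{supp} and \ref{def}c,
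$$A_1\prod_l(t-p_l)^{m_l}\equiv B_1\pmod{Q_-},\qquad|m_l|\leq kr,\quad\deg A_1,\deg B_1=O(j).$$
The polynomials $A_1,B_1$ are not both zero, so neither is zero. Put $Q_1=Q_-/\gcd(Q_-,A_1)$. The residue of $\prod(t-p_l)^{m_l}$ modulo $Q_1$ is determined by $A_1$ and $B_1$. It therefore has transcendence degree less than some $s=O(j)$.

At least $n/(2kr)$ of the $m_l$ are nonzero. Otherwise the congruence would be an equality for degree reasons, and $\rho=1$. For small $\gamma$, some value $m\ne0$ thus occurs at least $s$ times, and $krs<\deg Q_1$. But then $c\mapsto c^m\bmod Q_1$ is injective on monic polynomials of degree $s$ prime to $Q$. So the transcendence degree is at least $s$, a contradiction.
\end{proof}

\subsection{Reduction to the diagonal}\label{red}
By \eqref{push} we may replace $\CG$ by $M$ in Theorem~\ref{van}. By Lemma~\ref{conv}, the direct image of $\CK$ under $\rho:Y^\circ\dashrightarrow(\kk[t]/Q)^\times$ lies in $\pD^{\leq0}$. The direct image of $\CG$ on $\Omega$ is its Fourier transform, tensored with $\CJ$ and a lisse sheaf. So it lies in $\pD^{\leq1}$. Since $Y$ is proper, the same holds for the direct image of $M$. Hence the fibre $\omega=0$ contributes only in degrees $\leq1$.

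In view of Lemma~\ref{off}, it remains to consider the diagonal $\CZ=\{\rho=1,\ \omega\ne0\}$. Call a complex \emph{negligible} if its $H^i_c$ vanishes for $i>n-j$. We will show that $M|_\CZ$ is negligible.

\section{The diagonal (Proof of Theorem \ref{van})}

\subsection{A filtration}\label{filt}
We cut $M|_\CZ$ into pieces whose stalks are direct summands of the stalks of $M$. Such pieces lie in $\pD^{\leq0}$ and have support quasi-finite over $\Omega$. Therefore
\begin{equation}\label{few}
\text{they are negligible where $\omega$ has fewer than $n-j$ distinct roots outside $\Sigma$.}
\end{equation}

\emph{Step 1.} Fix $o(p)$ and all $\ord_pa_i$ at the points $p\in\Sigma$ which are not screens. This stratifies $\CZ$. The remaining roots of the $a_i$ move on the curve $X=(\BP^1\setminus\Sigma)\cup\{\text{screens}\}$, where $\CF$ is lisse. We order these roots. The original complex is recovered by taking the direct image and the invariants under permutations.

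Let $\CE_i\subset\CF_i|_X$ be the subsheaf with stalk $V_i$ at each screen and full stalks elsewhere. Consider one moving root $u$ of $a_i$. Let $M^\pm$ be the complex obtained when $F_i(u)$ is replaced by $K_i^\pm(u)$. A lisse sheaf can be taken out of $\Psi$, so \eqref{Fi} gives
$$M=\Cone\big(\CF_i(u)\otimes M^+\to(\CF_i/\CE_i)(u)\otimes\Cone(M^-\to M^+)\big)[-1].$$
The inclusion $\CE_i\subset\CF_i$ now gives a triangle, split on stalks,
$$\CE_i(u)\otimes M^+\to M\to(\CF_i/\CE_i)(u)\otimes M^- .$$
For all the moving roots together, $M$ is the total complex of a cube. The inclusions $\CE_i\subset\CF_i$ filter it by the number of roots of the second kind, compatibly with permutations.

In a graded piece some roots are \emph{frozen} at given screens. After taking invariants they form factors labelled $K_i^-$. The other roots are \emph{free}. The piece is a sum of complexes $M^\flat\otimes\bigotimes_{u\text{ free}}\CE_i(u)$. Here $M^\flat$ belongs to a model in which each free root is a factor of degree one labelled $K_i^+$.

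\emph{Step 2.} The free roots of $a_i$ at a point $p\notin\Sigma$ contribute a tensor power of $\CF_{i,p}$ to the stalk of $\bigotimes\CE_i(u)$. Split it into isotypic components for the symmetric group, indexed by Young diagrams. The components with more than $o(p)$ columns are spanned by the tensors which are symmetric in some $o(p)+1$ slots. When $p$ splits into several points, such a tensor has the same property at one of them. So these components, for all $i$ and $p$, form a subsheaf.

By Lemma~\ref{def}b, the stalks of $M^\flat$ have no invariants under the permutations of $o(p)+1$ roots of $a_i$ at $p$. Hence this subsheaf contributes nothing after taking invariants. We replace $\bigotimes\CE_i(u)$ by the quotient $\CS$.

\emph{Step 3.} We filter $\CS$ by examining its specialization maps, which go from a point to a more generic one. For a screen $v$ of type $e$, let $g_{i,v}$ be the number of free roots of $a_i$ at $v$, minus $e_io(v)$. Suppose that a point $p$ splits off from $v$. The image of the specialization map involves at $p$ only diagrams with at most $\dim V_i=e_i$ rows and at most $o(p)$ columns. So along a nonzero specialization map no $g_{i,v}$ decreases. We may therefore filter $\CS$ so as to fix all $g_{i,v}$.

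For a given component, call a root $p\notin\Sigma$ of $\omega$ \emph{pure of type $e$} if its $i$-th diagram is the rectangle with $e_i$ rows and $o(p)$ columns, for every $i$. Simple roots are pure. Once the $g_{i,v}$ are fixed, only pure points of type $e$ can split off from a screen of type $e$. A pure component is spanned by tensors taken from subspaces of dimensions $e_i$. So by the same count a pure point splits only into pure points of its own type. We may therefore filter again, by the sum of $o(p)$ over the impure points. In the graded pieces impure points split only into impure points.

Each component of a stalk thus determines a factorization into pairwise coprime polynomials
$$\omega=\zeta\,\omega_\Sigma\,f\prod_ec_e ,\qquad\zeta\in\BG_m .$$
Here $\omega_\Sigma$ is the monic part fixed in Step 1, and $f$ collects the impure points. The polynomial $c_e$ collects the pure points and the screens of type $e$. In a graded piece the specialization maps respect this factorization. So the piece is the $!$-direct image of a complex on the space $\CP$ of points of $\CZ$ equipped with such a factorization. We fix the degrees of $f$ and of the $c_e$.

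\subsection{Passage to constant coefficients}\label{const}
By \eqref{few} we may assume that our piece has a nonzero stalk at which $o(v)<j$ for all screens $v$. By Lemma~\ref{supp}, the $g_{i,v}$ and the numbers of frozen roots are then $O(j)$. All roots of $f$ are multiple, so we may also assume that $\sum\deg c_e\geq n-1-2j$. Fix a type $e$ with $m=\deg c_e\geq n/C$. From now on $v$ denotes a screen of this type.

Write $\omega=\omega^0c$ with $c=\zeta c_e$. We map $\CP$ to the space of $(f,(c_{e'})_{e'\ne e})$, which has dimension $\leq n-1-m$. By \eqref{few} we discard the closed set where $\omega^0$ has fewer than $n-m-j$ distinct roots outside $\Sigma$. On the other fibres, the multiple roots of $\omega^0$ and the zeros of $\omega$ in $\Sigma\setminus\{v\}$ have total multiplicity $O(j)$.

Let $C_0$ be a large constant, to be fixed in the proof of Proposition~\ref{loc}. Put
$$R=C_0j,\qquad b=-n+C_0j,\qquad J=(C_0+1)j .$$
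We also discard the closed set where some $\ord_vc\geq R+J$. A remaining fibre is a finite disjoint union of closed subsets of one open set $O\subset\kk[t]_{\leq m}$. This set is defined by three conditions: $\deg c=m$; $\ord_vc<R+J$ for all $v$; and all roots of $c$ lie in the curve $X_0$ obtained from $X$ by removing the roots of $\omega^0$ and the screens of other types. Since $b+2(m+1)-J+2(n-1-m)=n-j$, it suffices to prove that on each fibre
\begin{equation}\label{goal}
H^i_c=0\quad\text{for }i>b+2(m+1)-J .
\end{equation}

Let $W\subset W_e|_{X_0}$ be the subsheaf whose stalk at each $v$ is the line of the screen. The stalk of $W^{(m)}$ at $c$ is $\bigotimes_p\Sym^{o(p)}W_p$. The \emph{Cartan component} of $\Sym^sW_p$ is the span of the $s$-th powers of the vectors $\bigotimes_i(u_{i1}\wedge\dots\wedge u_{ie_i})$. It has a canonical complement, which is zero if $s=1$ or $p$ is a screen. The Cartan components form a subsheaf $\CC^{(m)}\subset W^{(m)}$.

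Only the free roots lying over $c$ or at the points $v$ can move in the fibre. The other roots contribute a constant vector space to $\CS$. We ignore it and take no invariants in these roots, which only enlarges our complex by a direct summand.

For the roots that move, let $\CS_0$ be constructed like our graded piece of $\CS$, with $\CE_i$ replaced by the constant sheaf $\Ql^{e_i}$. Fix isomorphisms $\phi_i:\Ql^{e_i}\to V_i$ at each $v$. At other points allow any injections $\phi_i:\Ql^{e_i}\to\CF_{i,p}$. The rule
$$\Big(\bigotimes_i\Lambda^{e_i}\phi_i\Big)^{o(p)}\otimes w\longmapsto\phi(w)$$
identifies the stalks of $\CC^{(m)}\otimes\CS_0$ with those of our piece. At $p\notin\Sigma$ this is the usual identification of the Cartan component with a product of rectangular Schur functors. The rule commutes with specialization, so it is an isomorphism of sheaves.

By Step 2, the invariants of $M^\flat\otimes\CS_0$ come from the models in which these roots of $a_i$ are distributed among $e_i$ factors labelled $K_i^+$. By Lemma~\ref{def}b, on the support each of these $|e|$ factors has the form
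\begin{equation}\label{col}
c_e\prod_v(t-v)^{\beta_v},\qquad\beta_v\leq1 .
\end{equation}
The exponents $\beta_v$ of the $e_i$ factors add up to $g_{i,v}$, so they are $O(j)$. Different choices of exponents give disjoint closed families. Fix one choice. Let $\CH$ be $M$ along the corresponding family, extended by zero to $\kk[t]_{\leq m}$. It is monodromic, because scaling $c$ only scales $\omega$. We have to prove \eqref{goal} for $\CC^{(m)}\otimes\CH$.

\begin{Prop}\label{loc}
a) We have $\CH\in D^{\leq b}$.

b) Let $c_0\ne0$ satisfy $\ord_vc_0<2(R+J)$ for all $v$. On the part of an \'etale neighbourhood of $c_0$ which lies over $O$, we have
$$\CH\simeq\CH_0(c|_{D_0})\otimes\bigotimes_v\CH_v\big(c\bmod(t-v)^R\big).$$
Here $D_0$ is a divisor of degree $O(j)$ containing no $v$, and each $\CH_v$ has zero costalk at the origin.

c) Fix the numbers $\ord_vc$ and write $c=c'\prod(t-v)^{\ord_vc}$. On this part of $O$, the complex $\CH$ is pulled back from $c'|_D$, for a divisor $D$ of degree $O(j)$ on which $c'$ does not vanish.
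\end{Prop}

\begin{proof}
We may assume that $\CH\ne0$. Near $c_0$ write $c=c'\prod c_v$, where $c_v$ is monic and has its roots near $v$. Split the factors \eqref{col} accordingly. Over $O$, Lemma~\ref{canc} removes in pairs the factors proportional to $c'$. It also removes the roots lying over the simple roots of $\omega^0$ outside $\Sigma$.

By Lemma~\ref{supp}, what remains is a model $Y_0\times\prod Y_v$ of degree $O(j)$. The model $Y_v$ consists of the twist, the frozen factors and the factors $c_v(t-v)^{\beta_v}$. The point of $Y_0$ is fixed, and $\rho_0=\rho_v=1$ on our family. So \eqref{kun} applies, with $\omega_v=\omega|_{D_v}$. If the $\ord_vc$ are fixed, the factorization of $c$ is global and the points of the $Y_v$ are fixed too. This proves c).

We now replace $Y_v$ by a model $Y_v^\vee$ at a fixed point. If $e=0$, take $Y_v^\vee=Y_v$. Otherwise $v$ is not a root of $Q$. By \ref{fact}, $\CN_v(\omega|_{D_v})$ is a shift of $M(Y_v)$ at any $\tilde\omega$ which agrees with $\omega$ on $D_v$. Locally on the family we can choose
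$$\tilde\omega=\zeta\,c_v\,(t-p)\,u,\qquad\deg\tilde\omega=n-1,$$
where $p$ is a fixed point, $u$ is monic, and $(t-v)c_v$, $t-p$, $u$, $Q$ are pairwise coprime. Use Lemma~\ref{canc} backwards to multiply each of the $|e|$ factors by $t-p$, so that their degrees become positive. Then apply Lemma~\ref{dual} to them in pairs. They turn into $(t-v)^{1-\beta_v}u$. Finally remove $u$ by Lemma~\ref{canc}.

We obtain a model $Y_v^\vee$ at a fixed point, where the new factors are $(t-v)^{1-\beta_v}$. The sheaf $\CN_v^\vee$ depends on $\tilde\omega$ through a bounded jet at $v$. We may require from the start that $\tilde\omega$ agree with $\omega$ on this divisor $D_v^\vee$ as well. Thus
$$\CH\simeq\CN_0(\omega|_{D_0})\otimes\bigotimes_v\CN_v^\vee(\omega|_{D_v^\vee})\,\Big[n-\deg D_0-\sum_v\deg D_v^\vee\Big].$$
This also holds where \eqref{col} is not a polynomial, since there the right side vanishes by Lemma~\ref{def}b. The degrees of $D_0$ and $D_v^\vee$ are $O(j)$, with a constant independent of $C_0$. Choose $C_0$ so that their sum is at most $C_0j$. This gives a) and the formula in b).

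It remains to compute the costalk. We have $\omega^0(v)\ne0$. So by \eqref{push} it suffices to show that $\pi_!\CG_v^\vee=0$ on $Y_v^\vee$.

Suppose that $v$ is the marked root. Where the sheaf is nonzero we have $B_v(v)\ne0$. Then the phase does not involve the coordinate $\omega(v)$, and $R\Gamma_c(\BA^1,\jmath_*\Ql)=0$.

Otherwise the phase is a linear form in $\omega|_{D_v^\vee}$, which vanishes identically only if $\rho_v=1$. In $Y_v^\vee$ all factors of sign $-\sigma$ have label $!$, and $|e|/2$ factors of sign $\sigma$ have label $\delta$. Taking the twist into account, $\sigma\ord_v\rho_v\geq l\geq1$ wherever the sheaf is nonzero. Hence $\rho_v\ne1$ there.
\end{proof}

\begin{Lem}\label{free}
Let $c^*$ be monic of degree $\leq2J$, with $c^*(v)\ne0$ for all $v$. Put $m'=m-\deg c^*$. On the space of polynomials $c$ of degree $m'$ prime to $c^*$, the complex $W^{(m')}(c)\otimes\CH(c^*c)$ has $H^i_c=0$ for $i>b+2(m'+1)-J$.
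\end{Lem}

\begin{proof}
Completeness of the system of screens gives an exact sequence
$$0\to W_0\to W\to\bigoplus_vT_v\to0 .$$
Here $W_0$ vanishes at all the screens, and generically has no constituent of rank one. The sheaf $T_v$ is constant of rank one, extended by zero across the screens other than $v$. So $W^{(m')}$ is filtered by the direct images of the external products of $W_0^{(m_0)}$ and the $T_v^{(m_v)}$, with $m_0+\sum m_v=m'$. One of these degrees is $\geq n/C$. We fix the other polynomials, and show that on the fibre the top $J$ degrees vanish.

Suppose that $m_0\geq n/C$. Fix the leading coefficient too. By Proposition~\ref{loc}a,c, the complex $\CH$ is pulled back from a complex in $D^{\leq b}$ on the group of units of $D$. By Lemma~\ref{conv}, the direct image of $W_0^{(m_0)}$ on this group lies in $\pD^{\leq m_0}$. So the cohomology vanishes above degree $b+m_0+\deg D$. For small $\gamma$ this is at most $b+2m_0-J$.

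Suppose that $m_v\geq n/C$. Let $c_1\in V=\kk[t]_{\leq m_v}$ be the corresponding polynomial, including the leading coefficient. Our complex $\CH'$ on $V$ is the pullback of $\CH$, extended by zero from the set where $c_1$ has no zero in a finite set $\Gamma\subset\BP^1\setminus\{v\}$. Let $L\subset V$ be defined by $\ord_vc_1\geq R$. Let $\Delta\subset L$ be the closed set where $\ord_vc_1\geq R+J$ or $\sum_{p\in\Gamma}\ord_pc_1\geq J$. It has codimension $\geq J$ in $L$.

Near a point of $L\setminus\Delta$, Proposition~\ref{loc}b applies, and fewer than $J$ points of $\Gamma$ matter. So locally $\CH'$ is the pullback of an external product under
$$c_1\mapsto\big(c_1\bmod(t-v)^R,\ c_1|_{D'}\big),\qquad v\notin D',\quad\deg D'=O(j).$$
For small $\gamma$ this linear map is onto. The first factor of the product has zero costalk at the origin. Hence the $!$-restriction of $\CH'$ to $L$ is supported on $\Delta$, and Lemma~\ref{lef} applies.
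\end{proof}

\subsection{End of the proof}
We claim that Lemma~\ref{free} holds with $\CC^{(m')}$ in place of $W^{(m')}$ and $J'$ in place of $J$, provided that $\deg c^*\leq2(J-J')$. For $J'\leq0$ this is trivial for every $c^*$, and we use induction on $J'$.

As in Step 3, filter $W^{(m')}$ by the total multiplicity $s$ of the points which carry the complement of the Cartan component. The subsheaf $s=0$ is $\CC^{(m')}$. The other graded pieces have $s\geq2$. They come from the spaces of coprime factorizations $c=fc'$, where $f$ is monic of degree $s$, has only multiple roots, and avoids the screens. Such $f$ form a set of dimension $\leq s/2$.

For fixed $f$ the sheaf is a multiple of $\CC^{(m'-s)}(c')$. The inductive hypothesis applies to $c^*f$ and $J'+1-s$. So these pieces have no cohomology above degree
$$s+b+2(m'-s+1)-(J'+1-s)=b+2(m'+1)-J'-1 .$$
The long exact sequence and Lemma~\ref{free} now prove the claim. The case $J'=J$, $c^*=1$ is \eqref{goal}. Theorem~\ref{van} is proved. \qed

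\section{Removing the screens (Proof of Theorem \ref{main})}

\subsection{Frames}\label{frames}
We may assume that $\gamma\leq1/2$. Put $j=\lfloor\gamma n/2\rfloor$. Until \ref{desc} we replace $\BF_q$ by an extension of degree tending to infinity, and $\nu$ by its composition with the norm. We still write $q$ for the size of the field. Constants implied by $\ll$ may depend on everything except this extension. A quantity is \emph{small} if it is $\ll q^{C-j/2}$.

We apply Deligne's equidistribution theorem \cite[3.5.3]{D}, \cite[9.2.6]{KS} to $G$. It gives $\eta>0$ and arbitrarily many points $v\in U(\BF_q)\cap\BA^1$, with $Q(v)\ne0$, having two properties. First, the Frobenius at $v$ is regular semisimple in $G$. Choose a basis of $\CF_v$ consisting of weight vectors for the maximal torus through it, in the preimage of $G$ in $GL_r$. Use the dual basis in $\CF_v^\vee$. Second, two sums of Frobenius eigenvalues over different sub-multisets of the weights differ by at least $\eta$. Fix $2^{2kr}\geq\sum_e\dim\overline W_e$ such points.

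At one of these points, let $\alpha_{il}$ be the eigenvalues on $\CF_{i,v}$. Take $|x_i|=1$, and put $y_{il}=x_i\alpha_{il}$ and $z=\chi(t-v)$. A \emph{frame} is a set $S$ of pairs $(i,l)$ with $\sum_{(i,l)\in S}\ep_i=0$. It defines coordinate subspaces $V_i$, hence a type and a line. A frame or a type is \emph{global} if all $e_i\in\{0,r\}$. Global frames correspond to the balanced sets of \ref{pred}, and for them $\dim\overline W_e=1$. For a sign $\sigma$ put
$$P_S^\sigma(z)=\prod_{(i,l)\notin S,\ \ep_i=\sigma}\Big(1-\frac{y_{il}z^\sigma}{\sqrt q}\Big)
\prod_{(i,l)\in S,\ \ep_i=-\sigma}\Big(1-\frac{y_{il}^{-1}z^\sigma}{\sqrt q}\Big),\qquad u_S=P_S^+P_S^- .$$

A label $!$ on the basis vector $(i,l)$ multiplies the $L$-function by $1-y_{il}z^{\ep_i}/\sqrt q$. A label $*$ multiplies it by $1-\sqrt q\,y_{il}z^{\ep_i}$. So the screen $(S,\sigma,l)$, with its twist, multiplies the product of the $L$-functions by the \emph{screen polynomial}
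$$z^{\sigma l}P_S^{-\sigma}(z),\qquad1\leq l\leq kr,$$
times a monomial in $x$ of absolute value $q^{|S|/4}$.

Let $\Lambda_S(f)$ be the constant term of $f/u_S$ on $|z|=1$, divided by that of $1/u_S$. This functional kills the screen polynomials of $S$. As $q\to\infty$, these polynomials and $u_S$ tend to the monomials $z^{-kr},\dots,z^{kr}$. Hence they form a basis of the span of these monomials, with transition coefficients $\ll1$.

For a product $F=\prod_vf_v(\chi(t-v))$ of Laurent polynomials, let $\sM_F$ be the moment with the extra weight $F$. Put
$$\sP_F(x)=\sum_{S\text{ global}}Z(x^S)\prod_{i\in S}x_i^N\prod_v\Lambda_S(f_v).$$

\begin{Lem}\label{base}
Let the $f_v$ be the screen polynomials of a complete system. For one global frame $S$, allow the screen polynomial to be replaced by $u_S$. If $|\Pi(x)|\gg1$, then $\sM_F(x)-\sP_F(x)$ is small.
\end{Lem}

\begin{proof}
Both $\sM_F$ and $\sP_F$ are multiplied by $\prod_{i\in S}x_i^{-N}$ under $x\mapsto x^S$; for $\sM_F$ this follows from \eqref{fe}. Suppose that this substitution exchanges $i$ and $i'$. Then it replaces $V_i,V_{i'}$ in each frame by the annihilators of $V_{i'},V_i$. The isomorphisms $\Lambda^{r-e}\CF\simeq\Lambda^e\CF^\vee\otimes\det\CF$ show that it preserves completeness. So we may assume that $S=\emptyset$.

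The sum over $X(Q,\nu)$ is a M\"obius sum, over $Q'\mid Q$, of sums over all characters modulo $Q'$ with restriction $\nu$. In these sums the Euler factors at $Q$ are omitted. We also omit the factors $L_{\infty,i}$ on both sides. The resulting $L$-functions are polynomials of degree $O(n)$, and they are $\ll1$ by \cite{D}. So the terms with $\deg(Q/Q')>j/2$ make a small contribution to $\sM_F$.

For any other $Q'$, regard the remaining roots of $Q$ as punctures. Let $N_d(Q')$ be the sum of the traces of $\CK[-|d|-1]$ over the points of $Y^\circ(\BF_q)$ with $\rho\equiv1\pmod{Q'}$. Up to the monomials noted above, the average over the characters modulo $Q'$ is $\sum_dN_d(Q')q^{-|d|/2}x^d$.

Suppose that all the $f_v$ are screen polynomials. Then $\sP_F=0$. Summation over $\omega$ detects the congruence $\rho\equiv1$. The unshifted sheaves have weights $O(1)$, since only $O(1)$ labels $*$ occur. So Theorem~\ref{van}, Deligne's bound and Lemma~\ref{betti} show that $N_d(Q')q^{-|d|/2}$ is small. This proves the lemma in this case.

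Suppose that $f_{v_0}=u_\emptyset$. This removes the Euler factors at $v_0$. Put $Q_s=Q'(t-v_0)^s$, and apply Theorem~\ref{van} to $Q_{s+1}$ with the marked root $v_0$. The trace of $\CJ$ is $1-q\cdot1_{\omega(v_0)=0}$. So the conclusion is now that
$$\big(N_d(Q_{s+1})-N_d(Q_s)\big)q^{-|d|/2}\quad\text{is small for every }s\geq0 .$$
For large $s$ the congruence modulo $Q_s$ forces $\rho=1$. The generating series of these diagonal sums is $Z(x)\prod\Lambda_\emptyset(f_v)=\sP_F(x)$, up to the same monomials. Thus the average and $\sP_F$ agree coefficient by coefficient up to small terms.

After multiplication by $\Pi$, the diagonal series is $\ll q^C$ on $|x_i|=q^{1/8}$, as in \ref{pred}. So its terms of degree $>n$ have a small sum on $|x_i|=1$. Hence the average modulo $Q'$ is $\sP_F(x)$ up to a small term. This does not depend on $Q'$, and the lemma follows.
\end{proof}

\begin{Lem}\label{two}
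Let $e$ be a type which is not global, and let $\phi\ne0$ be a $G$-invariant functional on $W_e$. Then $\phi$ is nonzero on the lines of two frames whose multisets of weights differ in some $\CF_i$.
\end{Lem}

\begin{proof}
Choose $i$ with $0<e_i<r$. Let $u$ be the basis vector of highest weight in $\CF_i$. This weight has multiplicity one. The vectors $u'$ such that $\phi$ vanishes on the image of $u'\wedge$ form an invariant subspace. It is proper because $e_i>0$, so it is zero. Hence $\phi$ is nonzero on some frame containing $u$. The same argument with contractions, using $e_i<r$, gives a frame not containing $u$.
\end{proof}

\subsection{Induction on the screens}
We have $\Lambda_S(z)=q^{-1/2}(p_S(x)+O(q^{-1}))$, where
$$p_S(x)=\sum_{(i,l)\notin S,\ \ep_i=-1}y_{il}+\sum_{(i,l)\in S,\ \ep_i=1}y_{il}^{-1}.$$
Call two frames $S,S'$ \emph{separated} if their multisets of weights differ in some $\CF_i$. Then $p_S-p_{S'}$ has a coefficient of size $\geq\eta$. So there is a subset of the unit torus, of measure $\geq1/2$, on which $\Pi$ and all these differences are $\gg1$. Take $x$ in this subset. For separated frames we have
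\begin{equation}\label{unity}
1=\frac{(z-\Lambda_{S'}(z))-(z-\Lambda_S(z))}{\Lambda_S(z)-\Lambda_{S'}(z)} .
\end{equation}
This expresses $1$ as a combination of screen polynomials of $S$ and $S'$, with coefficients $\ll\sqrt q$.

Start from $F=1$ and expand repeatedly, using a new point $v$ each time. In each term the lines of the screens will remain independent in $\bigoplus\overline W_e$. There are three kinds of steps, taken in this order.
\begin{enumerate}
\item Suppose that the lines do not span $\overline W_e$ for some type which is not global. Choose $\phi\ne0$ vanishing on them, and use \eqref{unity} with the frames of Lemma~\ref{two}.
\item Suppose that at least two global types have no screen. Their frames are separated, and we use \eqref{unity} for them.
\item Suppose that only one global frame $S$ is left. Expand $1$ in terms of $u_S$ and the screen polynomials of $S$.
\end{enumerate}
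After $O(1)$ steps every term satisfies the hypothesis of Lemma~\ref{base}. Since $\sM_F-\sP_F$ is linear in each $f_v$, we conclude that $\sM(x)-\sP(x)$ is small on our subset.

Let $E_d$ be the coefficient of $x^d$ in $\Pi\cdot(\sM-\sP)$. If $\|d\|_\infty>N+n$, only $\sP$ contributes, and \ref{pred} gives
\begin{equation}\label{tail}
|E_d|\leq C^nq^{C-(\|d\|_\infty-N)/8}.
\end{equation}
The other terms form a Laurent polynomial of bounded degree which is small on a set of measure $\geq1/2$. Hence all its coefficients are small.

\subsection{Return to a fixed field}\label{desc}
Now let $q$ be the original field size. Let $e_m$ be the value of $\#X(Q,\nu)\cdot E_d$ over $\BF_{q^m}$, for $\|d\|_\infty\leq N+n$. We claim that $e_m=\sum\pm\beta^m$, with $O_{q,\CF}(C^n)$ numbers $\beta$ independent of $m$.

The M\"obius sum over $Q'$ is a trace of Frobenius on a direct sum over the at most $2^n$ divisors $Q'$ over $\kk$ with $Q/Q'$ squarefree. In it the M\"obius function is given by the sign character on the roots of $Q/Q'$. Each summand is the cohomology which computes $N_d(Q')$, tensored with that of $(\kk[t]/Q')^\times/\BG_m$. The term $Q'=1$ is zero or a product of $L$-functions of the $\CF_i$, with the Euler factors at $Q$ omitted. The diagonal sums are $N_d(Q^s)$ with $s=O(1)$. The factors $\Pi$ and $L_{\infty,i}$ contribute polynomially many terms. So the claim follows from Lemma~\ref{betti}.

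We have shown that $e_m\ll q^{m(n+C-j/2)}$ as $m\to\infty$. Hence every $\beta$ which does not cancel satisfies $|\beta|\leq q^{n+C-j/2}$. Now take $m=1$. Since $\#X(Q,\nu)\geq C^{-n}q^{n-1}$ for $q\geq5$, we get
$$E_d=O_{q,\CF}(C^nq^{-j/2}).$$
Combine this with \eqref{tail}. For small $\delta$ and large $q_0$, it gives $\Pi\cdot(\sM-\sP)=O_{q,\CF}(q^{-\delta n})$ on $q^{-2\delta}\leq|x_i|\leq q^{2\delta}$. Every point of the smaller region is the centre of a small disc on whose boundary $|\Pi|$ is bounded below independently of $Q$. So the maximum principle removes $\Pi$. Theorem~\ref{main} is proved. \qed

\subsection{Elliptic curves (Proof of Corollary \ref{ell})}
For a non-isotrivial curve $G=PGL_2$ \cite[3.5.5]{D}. Taking $\ell\in\{2,3\}$ gives $\mu(\CF)\leq48$, so $q_0$ depends only on $k$.

At $x=1$ the Euler factors of $Z$ are means of $|L_P|^{2k}$, and so are positive. The primes dividing $Q$ satisfy $\sum|P|^{-1}=O_q(\log\log n)$ and $\sum\deg P/|P|=O_q(\log n)$. Hence $\CA(1)$ is at least a negative power of $\log n$. Moreover $\CA(e^{y/N})/\CA(1)\to1$, uniformly for bounded $y$.

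It follows that $N^{-k^2}\sP(e^{y/N})/\CA(1)$ has the same limit as it would for $\CA\equiv1$. This holds first away from the polar hyperplanes, and then at $y=0$ by Cauchy's formula. For $\CA\equiv1$, the function $\sP$ is, up to a monomial, Weyl's formula for the character of $GL_{2k}$ with highest weight $(N^k,0^k)$. The dimension of this representation is asymptotic to $N^{k^2}\prod_{i<k}i!/(i+k)!$. Finally, $N\sim2n$. \qed

\section{Appendix}

Here we prove the bound for Betti numbers used above. We keep the notation of \ref{scr}, with any system of $O(1)$ screens and at most $n'$ punctures.

\begin{Lem}\label{betti}
The total dimension of $H_c^*(\{y\in Y^\circ:\rho\equiv1\bmod Q\},\CK)$ is at most $C'C^{n+n'+|d|}$. The constant $C'$ depends only on $k$, $\CF$ and the order of $\nu$.
\end{Lem}

Up to shift and twist, $R\Gamma_c(Y\times\Omega,\CG)$ is this cohomology, or an extension of two such complexes if a root is marked. So it satisfies the same bound.

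\begin{proof}
Stratify by the multiplicities of the $a_i$ at the screens and at the points outside $U$. The number of strata and the dimensions of the stalks at these points are polynomial in $|d|$. So we may assume that the roots avoid $\Sigma$, at the cost of changing $h$. Pass to a Kummer cover of $\BG_m$ which trivializes $\CL_\nu$. Betti numbers can only grow under reduction modulo $\ell$. By \ref{modl}, it then suffices to bound the $\BF_\ell$-Betti numbers of the corresponding subvariety in a product of $\BG_m$ and $2kr$ symmetric powers of $\varphi^{-1}(\BA^1\setminus\Sigma)$.

The ring of functions on $\varphi^{-1}(\BA^1)$ is free of rank $\leq\mu$ over $\kk[t]$. A divisor of degree $m$ is an ideal in it. This ideal has a unique triangular basis matrix $H$ in Hermite normal form, and its norm is $\det H$. Stratify by the degrees of the diagonal entries. The condition of being an ideal reads $TH=HT'$, where $T$ runs over the multiplication matrices of a basis, and $T'$ is a uniquely determined polynomial matrix. Coprimality to $\Sigma$ is expressed by adjoining an inverse. So every stratum is an affine variety given by $O(n+n'+|d|)+O_{\CF,\nu}(1)$ variables and equations, of degree $O(1)$.

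It remains to apply Katz's bound \cite[Theorem 12]{K2}. For a polynomial $f$ of degree $\leq s$ on $\BA^m$, it says that $H^*_c(\BA^m,\CL_\psi(f))$ has total dimension at most $3(s+2)^m$. A variety with equations $f_i=0$ reduces to this case through $f=\sum y_if_i$.

Katz's argument also works modulo $\ell$, as follows. Let $B_m$ be the largest total dimension modulo $\ell$. The cohomology vanishes below degree $m$. Above degree $m$ it is a quotient of the cohomology of a generic hyperplane, by the weak Lefschetz theorem of \cite{K1}, whose proof applies to finite coefficients. The Euler characteristic is unchanged by reduction. Hence $B_m\leq2B_{m-1}+3(s+2)^m$, which gives an exponential bound.
\end{proof}

\end{document}
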